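\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Gh}{\widehat G}

\begin{document}

\title[Lossless communication networks]{Designing lossless,
almost Ramanujan communication networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graph of degree $d$ is lossless if every small set of nodes has
nearly $d$ times as many neighbors as it has elements. We construct
any number $g$ of networks of fixed degree on the same $n$ nodes which
satisfy the cube property of Jordan and Livn\'e, and whose components
are both lossless and almost Ramanujan. Each network has only
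$O((\log n)^{g-1})$ components. For $g\geq 3$ some power of $\log n$
is necessary in any construction by commuting permutations. For a
single network we obtain explicit lossless expanders whose nontrivial
eigenvalues are $O(\sqrt d\,)$, the optimal order of magnitude.
\end{abstract}

\maketitle

There are two standard senses in which a $d$-regular graph $G$ can be
an optimal network. The first is spectral. Let $\lambda(G)$ be the
norm of the adjacency matrix $\Ad(G)$ on the functions of sum zero.
For large graphs it cannot be essentially smaller than $2\sqrt{d-1}$,
and the Ramanujan graphs of \cite{LPS} attain this value. The second
is combinatorial. A {\em unique neighbor} of a set $S$ of nodes is a
node adjacent to exactly one element of $S$. Call $G$
{\em $(\eps,\eta)$-lossless} if every $S$ with $|S|\leq\eta|G|$ has at
least $(1-\eps)d|S|$ unique neighbors. Random graphs are essentially
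optimal in both senses. However Kahale (\cite{Kah}) showed that
eigenvalue bounds guarantee only about $d|S|/2$ neighbors, and Kamber
and Kaufman (\cite{KK}) found arithmetic Ramanujan graphs containing
small sets with no unique neighbor. Explicit lossless graphs were
first obtained by Hsieh, Lubotzky, Mohanty, Reiner and Zhang
(\cite{HLMRZ}), following the one-sided examples of \cite{CRVW}. We
know of no earlier explicit family which is lossless, with $\eta$
independent of the size, and has $\lambda=d^{1/2+o(1)}$.

In \cite{Liv} Livn\'e used Hilbert modular forms and the cubical
complexes of \cite{JL} to put $g$ Ramanujan networks, of different
colors, on the same nodes. They have the {\em cube property}: edges of
distinct colors issuing from one node span a unique cube. The
existence of a lossless counterpart was posed as a problem by Cohen,
Leigh, Reiner, Ta-Shma and Tzalik (\cite{CLRTT}). For two colors one
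can combine \cite{HLMRZ} with \cite{LH}. In higher dimension, as they
point out, even probabilistic constructions are lacking. A Cartesian
product on $n$ nodes has the cube property, but its colors break into
components of only $n^{1/g}$ nodes. We shall prove the following

\begin{theorem}
\label{main}
For every $0<\eps\leq 1$ there is a $d_0$ with the following property.
Fix $g\geq 1$ and degrees $d_1,\dots,d_g\geq d_0$. Then for infinitely
many $n$ one can construct, in deterministic time polynomial in $n$,
regular networks of these degrees on the same $n$ nodes, so that
\begin{enumerate}
\item the networks have the cube property;
\item the $j$th network is a disjoint union of $O((\log n)^{g-1})$
copies of one graph $G_j$;
\item $G_j$ is $(\eps,d_j^{-35})$-lossless;
\item $\lambda(G_j)\leq c\sqrt{d_j}\,(\log d_j)^{3/2}$, with $c$ an
absolute constant.
\end{enumerate}
\end{theorem}

Thus in every color all sets of up to a constant times
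$n/(\log n)^{g-1}$ nodes expand losslessly. For one color the
logarithm in (4) can be removed:

\begin{theorem}
\label{onecolor}
For $0<\eps\leq 1$ and every $d\geq 10^6\eps^{-3}$ one can construct
in deterministic polynomial time an infinite family of $d$-regular
$(\eps,d^{-35})$-lossless graphs with $\lambda\leq 500\sqrt{d/\eps}$.
\end{theorem}

These results stop short of the ideal in two ways. We do not reach the
Ramanujan constant $2$. Also, the problem of \cite{CLRTT} concerns
sets of linear size, and we solve it only up to a power of $\log n$.
Proposition~\ref{lower} shows that such a loss is forced when three or
more colors are given by commuting permutations, as ours are.

In Section 1 we reduce Theorem~\ref{main} to the construction of a
single graph with an exponentially large abelian group of symmetries.
That graph is built in Section 2. We first make a graph of larger
degree in which the {\em absolute number} of collisions per node is
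small, a property which every subgraph inherits. We then pass to a
subgraph with small eigenvalues. Because of the symmetry, this
subgraph can be found by exhaustive search. Section 3 contains the
proof of Theorem~\ref{onecolor} and an unbalanced version.

Several of our tools are borrowed. Placing random graphs of bounded
size on an explicit skeleton is the method of
\cite{CRVW,HLMOZ,HLMRZ}. Our skeleton starts from a variant of the
groups of Kaufman and Oppenheim (\cite{KO}), analyzed through angles
between subgroups as in \cite{ErJ}, and is enlarged by a code in the
spirit of \cite{ALW}. Dinur, Lin and Vidick (\cite{DLV}) passed from
large abelian covers (see \cite{JMOPT}) to spectrally expanding
cubical complexes, and we use the same passage. The argument of 2.5
adapts \cite{BL} and \cite{ACKM}.

\section{Lossless networks and the cube property}

Graphs are finite and simple. Constants implied by $O(\cdot)$ may
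depend on $\eps$, $g$ and the degrees. Throughout, $A=\FF_2^r$, where
$r\geq 1$ is the parameter which tends to infinity. An
{\em $A$-graph} is a graph $G$ with a free action of $A$ for which
$G\to G/A$ is a covering of a simple graph. The statement we actually
prove is the following

\begin{theorem}
\label{sym}
Let $0<\eps\leq 1$ and $d\geq d_0(\eps)$. For each $r$ one can
construct in time $2^{O(r)}$ a $d$-regular $(\eps,d^{-35})$-lossless
$A$-graph $G$ with $|G/A|=O(r)$ and
$\lambda(G)\leq c\sqrt d\,(\log d)^{3/2}$.
\end{theorem}

To deduce Theorem~\ref{main}, take such graphs $G_1,\dots,G_g$ of the
given degrees, and put $m_j=|G_j/A|$. For $d_0$ large they are
connected, by the eigenvalue bound. In their Cartesian product give
color $j$ to the edges which change the $j$th coordinate. Let $X$ be
the quotient of this product by the group of $(a_1,\dots,a_g)\in A^g$
with $\sum a_j=0$. It has $n=2^r m_1\cdots m_g$ nodes, so the running
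time is polynomial in $n$. The colored graph $X$ is covered by the
product of the $G_j$, and it covers the product of the $G_j/A$. The
first covering shows that the required cubes exist, and the second
that they are nondegenerate and unique. Fixing all coordinates but the
$j$th embeds $G_j$ in $X$ as a component of color $j$, because the
actions are free. Hence this color has $\prod_{i\neq j}m_i=O(r^{g-1})$
components. As $r\leq\log_2 n$, Theorem~\ref{main} follows.

By K\"onig's theorem $\Ad(G_j/A)$ is a sum of $d_j$ permutation
matrices. Their lifts to $X$ commute when their colors differ. For
such systems a logarithmic loss cannot be avoided:

\begin{proposition}
\label{lower}
Suppose that the adjacency matrices of three networks on $n$ nodes are
sums of at most $d$ permutations each, and that permutations of
different colors commute. Suppose that in each color every set $S$ of
at most $s$ nodes has at least $2|S|$ neighbors, where $s\geq 2$. Then
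$s^2\lfloor\log_2 s\rfloor\leq 7dn^2$.
\end{proposition}

\begin{proof}
Let $\Lambda_j$ be the group generated by the permutations of color
$j$. Its orbits have more than $s$ elements, so there are at most
$w=n/s$ of them. Fix an orbit $O$ of $\Lambda_1$. For $j=2,3$ let
$B_j$ be the group of permutations of $O$ induced by the stabilizer of
$O$ in $\Lambda_j$. As $\Lambda_j$ permutes the $\Lambda_1$-orbits,
the orbits of $B_j$ are the traces on $O$ of those of $\Lambda_j$. The
group $B_2B_3$ centralizes a transitive group, so it acts freely on
$O$. Hence $|B_j|\geq|O|/w$ and $|B_2B_3|\leq|O|$. The abelian group
$B=B_2\cap B_3$ therefore has at most $w^2$ orbits on $O$.

Choose representatives for them. A permutation of color $1$ sends a
representative to a translate of a representative by an element of
$B$, and at most $L=\lfloor dw^2\rfloor$ elements arise in this way.
The walks of length $l=\lfloor\log_2 s\rfloor$ from a representative
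thus have at most
\[ L\binom{l+L}{L}\leq L\,(3/2)^l3^L\leq(3/2)^l6^L \]
endpoints. By the expansion hypothesis they have at least $2^l$. Hence
$l\leq 7L$.
\end{proof}

\section{Lossless graphs with many symmetries}

\subsection{Frames}
Fix $k\geq 4$. A {\em frame} is a finite set $Z$ with a partition into
{\em cells of type $i$} for each $1\leq i\leq k$, and a partition into
{\em blocks of type $\{i,j\}$} for each pair $i\neq j$. A block of
type $\{i,j\}$ is required to be a union of cells of type $i$, and
also a union of cells of type $j$. Let $E_i$ be the operator of
averaging over the cells of type $i$, and $E$ that of averaging over
$Z$. The frame is {\em $\gamma$-mixing} if
\[ \|E_iE_jE_l-E\|\leq\gamma\qquad\text{for all distinct }i,j,l. \]
A map of frames is a {\em covering} if it takes each cell and each
block bijectively onto one of the same type. We want frames in which
two types together stay inside a bounded set, while any three types
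mix completely.

\begin{proposition}
\label{frames}
Given $k$ and $0<\gamma<1$ there is a frame $Z_0$ with the following
property. For each $r$ one can construct in time $2^{O(r)}$ a
$\gamma$-mixing frame $Z$, a covering $\pi:Z\to Z_0$, and a free
action of $A$ on $Z$ which preserves the fibers of $\pi$ and permutes
the cells of each type, so that $r\leq|Z/A|=O(r)$.
\end{proposition}

We begin the proof without the group $A$. Put $K=\binom k2$ and number
the pairs $\kappa=\{i,j\}$ by $1,\dots,K$. Let $p$ be a large prime.
In $\SL_K(\FF_p[t])$ consider the groups of elementary matrices
\[ U_\kappa=e_{\kappa,\kappa+1}(\FF_p)\quad(\kappa<K),\qquad
   U_K=e_{K,1}(\FF_p t). \]
Let $U_I$ be generated by the $U_\kappa$ with $\kappa\in I$, let
$\Gamma$ be generated by all of them, and let $\Gamma_N$ be the image
of $\Gamma$ modulo $t^N$. The element
$e_{12}(1)\cdots e_{K-1,K}(1)e_{K,1}(t)$ has trace $K+t$, hence
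infinite order. So $|\Gamma_N|\to\infty$, while
$|\Gamma_{N+1}|\leq p^{K^2}|\Gamma_N|$.

Suppose $\kappa\notin I$, and order the basis as
$\kappa+1,\dots,K,1,\dots,\kappa$. A diagonal matrix with entries $1$
and $t$ then conjugates $U_I$ into the unitriangular group over
$\FF_p$. So $U_I$ is finite, its entries have degree at most $1$, and
it injects into $\Gamma_N$ for $N\geq 2$.

On functions on $\Gamma_N$ let $P_I$ be averaging over the cosets
$xU_I$, and let $P$ be averaging over $\Gamma_N$.

\begin{lemma}
\label{angles}
Put $\theta=p^{-1/2}$ and assume $K\theta\leq 1/2$. If
$I_1\cup I_2\cup I_3=\{1,\dots,K\}$ then
$\|P_{I_1}P_{I_2}P_{I_3}-P\|\leq 48K^2\theta$.
\end{lemma}

\begin{proof}
Put $Q_\kappa=1-P_\kappa$. For $\kappa\neq\nu$ we claim that
\[ \|P_\kappa P_\nu-P_\nu P_\kappa\|\leq 2\theta,\qquad
   Q_\kappa Q_\nu+Q_\nu Q_\kappa\geq-\theta(Q_\kappa+Q_\nu). \]
Both are clear for commuting projections. If $U_\kappa$ and $U_\nu$ do
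not commute, they generate a Heisenberg group of order $p^3$, and it
suffices to check its irreducible representations of dimension $p$.
There $P_\kappa$ and $P_\nu$ project onto the lines spanned by a delta
function and by a constant function on $\FF_p$. Hence
$\|P_\kappa P_\nu\|=\theta$ and $Q_\kappa+Q_\nu\geq 1-\theta$. The
latter gives $(Q_\kappa+Q_\nu)^2\geq(1-\theta)(Q_\kappa+Q_\nu)$, and
the claim follows.

Consequently $L=\sum_{\kappa\in I}Q_\kappa$ satisfies
$L^2\geq(1-K\theta)L\geq L/2$. Its kernel is the image of $P_I$, so
$\|(1-P_I)f\|\leq 2\|Lf\|$ for all $f$. Let $\Pi$ be a product of at
most $3K$ factors $P_\kappa$, in which exactly the indices in $I$
occur. Moving $Q_\kappa$ past the factors until it meets $P_\kappa$
gives $\|Q_\kappa\Pi\|\leq 6K\theta$ for $\kappa\in I$. Hence
\[ \|\Pi-P_I\|=\|(1-P_I)\Pi\|\leq 12K^2\theta. \]
Apply this to the three products $\prod_{\kappa\in I_a}P_\kappa$ and
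to their product.
\end{proof}

Fix $p$ with $48K^2\theta\leq\gamma/2$. Let $I(i)$ be the set of pairs
not containing $i$. We make $\Gamma_N$ a frame: the cells of type $i$
are the cosets of $U_{I(i)}$, and the blocks of type $\kappa$ are the
cosets of the group generated by all $U_\nu$ with $\nu\neq\kappa$.
This group contains $U_{I(i)}$ when $i\in\kappa$. No pair contains
three types, so the frame is $\gamma/2$-mixing by the lemma. For
$N\geq N_0\geq 2$ the reduction $\Gamma_N\to\Gamma_{N_0}$,
$x\mapsto\bar x$, is a covering.

\subsection{Adjoining a code}
Put $\delta=\gamma^2/4$, let $h$ be the largest size of a block, and
fix $N_0\geq 2$ with $|\Gamma_{N_0}|\geq h/\delta$. Let $F$ be a large
finite field of characteristic $2$, with $|F|\geq|\Gamma_{N_0}|$ and
$|F|\geq 4/\delta$. Label the elements of $\Gamma_{N_0}$ by distinct
elements of $F$, and let $C_0$ be the space of functions
$\Gamma_{N_0}\to F$ given by polynomials of degree $<h$. A nonzero
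such function vanishes on a proportion at most $\delta$ of the points,
and the values at any $h$ points can be prescribed.

We use the existence of explicit good codes of large distance
(\cite{ABNNR}). If $F$ is large enough in terms of $\delta$, one can
construct in polynomial time an $\FF_2$-subspace $C_1\subset F^\ell$
of dimension $r$, with $\ell=O(r)$, whose nonzero words have at most
$\delta\ell/4$ zero coordinates.

Take the least $N$ for which the fibers of $\Gamma_N\to\Gamma_{N_0}$
have at least $|F|\ell$ elements. Then $r\leq|\Gamma_N|=O(r)$. Choose
a map $x\mapsto(u(x),y(x))$ from $\Gamma_N$ to
$F\times\{1,\dots,\ell\}$ which on each fiber takes no value more than
twice the average number of times. Regard
$c=(c_0,c_1)\in C=C_0\oplus C_1$ as the function
\[ c(x)=c_0(\bar x)+u(x)\,c_1(y(x)) \]
on $\Gamma_N$. If $c_1(y)\neq 0$, then on a given fiber only one value
of $u$ makes this vanish. So for $c_1\neq 0$ the proportion of zeros
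is at most $2(\delta/4+1/|F|)\leq\delta$. Thus every $c\neq 0$
vanishes on a proportion at most $\delta$ of $\Gamma_N$.

Let $C^*$ be the $\FF_2$-dual of $C$. For $T\subset\Gamma_N$ let
$W_T\subset C^*$ consist of the functionals which depend only on the
restriction to $T$. Put $Z=\Gamma_N\times C^*$. Its cells and blocks
are the sets $T\times(w+W_T)$, where $T$ is a cell or block of
$\Gamma_N$ and $w\in C^*$. Define $Z_0=\Gamma_{N_0}\times C_0^*$ in
the same way, and let $\pi$ be reduction on the first factor and
restriction on the second. For a cell or block $T$, already $C_0$ maps
onto $F^T$. So $W_T$ and its counterpart in $C_0^*$ are both the dual
of $F^T$, and $\pi$ is a covering. The annihilator of $C_0$ in $C^*$
is isomorphic to $A$. It acts on $Z$ by translations, with
$|\Gamma_N||C_0|$ orbits.

It remains to check mixing. The functions on $Z$ are the orthogonal
sum over $c\in C$ of the spaces of functions $f(x)(-1)^{w(c)}$. On the
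space indexed by $c$, the operator $E_i$ acts as
$f\mapsto\one_{\Omega_i}P_{I(i)}f$, where $\Omega_i$ is the union of
the cells of type $i$ on which $c$ vanishes identically. For $c=0$ we
use the mixing of $\Gamma_N$. For $c\neq 0$ we have $E=0$, and
pointwise
\[ |E_iE_jE_lf|\leq\one_{\Omega_i}P_{I(i)}P_{I(j)}P_{I(l)}|f|. \]
Since $\Omega_i$ has density at most $\delta$, the right side has norm
at most $(\sqrt\delta+\gamma/2)\|f\|=\gamma\|f\|$. This proves
Proposition~\ref{frames}.

\subsection{The graph at the bottom}
Fix a degree $D\geq 64$ and set
\[ k=\lfloor D^{1/3}\rfloor,\qquad\tau=D^{-6},\qquad\gamma=D^{-23}. \]
Assign to each index $1\leq a\leq D$ a type $i(a)$, as evenly as
possible. Type $i$ is then used $D_i$ times, with
$k^2\leq D_i\leq 2k^2$. Take $Z_0$ from Proposition~\ref{frames} and
an even integer $M$. The set $V_0=Z_0\times\{1,\dots,M\}$ is a frame,
whose cells and blocks are the preimages of those of $Z_0$. For each
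index $a$ and each cell of type $i(a)$ we shall choose a perfect
matching of that cell. Its edges are said to {\em belong} to the cell.

Given a set $S$ of nodes, call a cell {\em light} if $S$ has density
at most $\tau$ in it, and {\em heavy} otherwise. An {\em $S$-fork} is
a path of length two joining distinct elements of $S$, both of whose
edges belong to light cells.

\begin{lemma}
\label{bottom}
For all large even $M$ the matchings can be chosen so that
\begin{enumerate}
\item their union is a simple graph;
\item the edges belonging to any cell of type $i$ form a graph with
$\lambda\leq 3\sqrt{D_i}$;
\item for every $S\subset V_0$, a family of edge-disjoint $S$-forks
has at most $2|S|$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the matchings uniformly and independently. Their number does
not depend on $M$. We show that as $M\to\infty$ the probability of (1)
stays bounded away from $0$, while those of (2) and (3) tend to $1$.
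For (2) this follows from Friedman's theorem (\cite{Fri}): a union of
$\Delta\geq 3$ random perfect matchings has
$\lambda\leq 2\sqrt{\Delta-1}+o(1)$ with probability tending to $1$.

For (1), choose the matchings one at a time. A new matching, on a cell
of size $m\geq 12D$, has to avoid a forbidden graph of degree at most
$D$. Let $n_j$ be the number of matchings with $j$ forbidden edges.
Given one of them, with $1\leq j\leq 2D$, fix a forbidden edge $xy$ in
it. For at least $m-6D$ of its oriented edges $x'y'$, none of $x'y'$,
$xx'$, $yy'$ is forbidden. Switching to $xx'$, $yy'$ lowers $j$ by
one, and the switch can be undone if $xy$ is known. So
$n_j(m-6D)\leq n_{j-1}Dm/2$, whence $n_j\leq Dn_{j-1}$. The mean of
$j$ is at most $D$, so $j\leq 2D$ with probability at least $1/2$.
This bounds the probability of $j=0$ from below in terms of $D$ alone.

Suppose that a family violates (3). Replace $S$ by a minimal nonempty
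subset $S'$ containing both ends of at least $2|S'|$ members, and keep
only those members. Light cells stay light. By minimality each
$T\subset S$ contains an end of at least $2|T|$ members. By Hall's
theorem we can therefore assign to every $x\in S$ two forks with an
end at $x$, all these forks being edge-disjoint. We bound the expected
number of such configurations.

A random matching on $m$ points contains $j$ given edges with
probability at most
\[ \frac1{(m-1)(m-3)\cdots(m-2j+1)}\leq\Bigl(\frac em\Bigr)^j. \]
Indeed the geometric mean of the factors in the denominator is least
for $j=m/2$, and by concavity
$2\sum_{j\leq m/2}\log(2j-1)\geq\int_0^m\log x\,dx$. So we give each
possible edge the weight $e/m$, where $m$ is the size of its cell.

Let $S$ have $s_z$ elements over $z\in Z_0$ and $s$ elements in all.
Put
\[ \psi=D^{-2}\sum_{a,b}E_{i(a)}E_{i(b)}\one_S,\qquad
   \tau_s=\min(\tau,s/M). \]
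The function $\psi$ is constant over each $z$, depends only on the
numbers $s_z$, and satisfies $\sum_zM\psi(z)=s$. Sum the weights of
the possible forks at a node over $z$, over the two indices, the
middle node and the other end. The result is at most $e^2D^2\psi(z)$.
It is also at most $e^2D^2\tau_s$, because $S$ has density at most
$\tau_s$ in a light cell. There are at most $\prod_z(eM/s_z)^{s_z}$
sets with the given $s_z$, the product being over $s_z>0$. Together
they contribute at most
\[ (e^5D^4\tau_s)^s\prod_z\Bigl(\frac{M\psi(z)}{s_z}\Bigr)^{s_z}
   \leq(e^5D^4\tau_s)^s, \]
by the inequality of arithmetic and geometric means. So (3) fails with
probability at most $\sum_{s\geq1}(s+1)^{|Z_0|}(e^5D^4\tau_s)^s$.
Since $e^5D^4\tau<1/2$, this tends to $0$ by dominated convergence.
\end{proof}

Fix such a choice with $M\geq 10D^2$. It is independent of $r$, and is
found by a finite search.

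\subsection{Counting collisions}
An {\em arc from $S$} is an ordered pair $(x,v)$ of adjacent nodes
with $x\in S$. It is {\em shared} if its head $v$ has another neighbor
in $S$.

\begin{proposition}
\label{host}
Let $D\geq 64$. For each $r$ one can construct in time $2^{O(r)}$ an
$A$-graph $\Gh$, the union of $D$ disjoint $A$-invariant perfect
matchings, so that
\begin{enumerate}
\item $|\Gh/A|$ is even and $10D^2r\leq|\Gh/A|=O(r)$;
\item $\lambda(\Gh)\leq 13D^{2/3}$;
\item if $|S|\leq D^{-23}|\Gh|$, then at most $21D^{2/3}|S|$ arcs from
$S$ are shared.
\end{enumerate}
\end{proposition}

\begin{proof}
The nodes are $V=Z\times\{1,\dots,M\}$, a $\gamma$-mixing frame which
covers $V_0$. Each cell receives the matchings of its image in $V_0$.
The result is $A$-invariant, and its quotient by $A$ covers the simple
graph on $V_0$. Part (1) is clear.

For (2), let $B=\sum_iE_i$, acting on functions of sum zero. In the
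expansion of $B^3$ the terms $E_iE_jE_l$ with distinct indices have
total norm at most $k^3\gamma\leq 1$. Those with $i=j$ or $j=l$ sum to
$2B^2-B$. The rest sum to $\sum_iE_iBE_i-B\leq\|B\|B$. Hence
$\|B\|^3\leq 1+3\|B\|^2$, so $\|B\|\leq 4$. By Lemma~\ref{bottom}(2),
\[ \lambda(\Gh)\leq\Bigl\|\sum_iD_iE_i\Bigr\|+3\sum_i\sqrt{D_i}
   \leq 8k^2+3\sqrt2\,k^2\leq 13D^{2/3}. \]

For (3), fix three distinct types $i,j,l$, and let $S_1$ be the set of
elements of $S$ whose cells of these types are all heavy. We claim
that $|S_1|\leq k^{-4}|S|$. Put $\rho=k^{-4}\tau/3$. As long as what
is left of $S_1$ has positive density less than $\rho$ in a cell of
one of the three types, delete its points in that cell. Only heavy
cells are treated, each at most once, and the heavy cells of one type
have total size at most $|S|/\tau$. So at most $k^{-4}|S|$ points are
deleted. The remaining set $S_2$ satisfies
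$E_iE_jE_l\one_{S_2}\geq\rho^3\one_{S_2}$. If it were nonempty, taking
the inner product with $\one_{S_2}$ would give
\[ D^{-22}/27\leq\rho^3\leq|S_2|/|V|+\gamma\leq 2D^{-23}, \]
which is false for $D\geq 64$. This proves the claim.

Thus all but $|S|/k$ elements of $S$ lie in at most two heavy cells.
Call an arc heavy or light according to the cell to which its edge
belongs. There are at most $2k^2\cdot 3|S|=6k^2|S|$ heavy arcs from
$S$.

At each node pair off the light arcs from $S$ which end there, leaving
at most one unpaired. Each pair is an $S$-fork. An edge carries at
most two arcs, so each fork has an edge in common with at most two
others. We can therefore select at least a third of the forks so that
they are edge-disjoint. A fork whose types lie in $\{i,j\}$ is
contained in a block of type $\{i,j\}$. This block, with its cells and
edges of these two types, maps isomorphically to a block of $V_0$.
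Apply Lemma~\ref{bottom}(3) to the image of the part of $S$ in each
block. We find that at most $2\binom k2|S|\leq k^2|S|$ forks were
selected. So there are at most $3k^2|S|$ pairs, and at most $9k^2|S|$
light arcs have the same head as another light arc. Any other shared
arc is heavy, or is the only light arc at the head of a heavy arc. The
total is at most $(9+6+6)k^2|S|$.
\end{proof}

The bound in (3) survives the removal of edges. We record the form in
which this will be used.

\begin{lemma}
\label{complete}
Let $d\leq D$, $21D^{2/3}\leq\eps d/2$ and $b\leq\eps d/4$. Let $H$ be
a spanning subgraph of $\Gh$ with all degrees in $[d-b,d-1]$, and
suppose that $\|\Ad(H)-q\Ad(\Gh)\|\leq\beta$ for some $q>0$. Then in
polynomial time one can add edges to $H$ to get a $d$-regular
$(\eps,D^{-23})$-lossless graph $G$ with
\[ \lambda(G)\leq 13qD^{2/3}+\beta+b. \]
If $H$ is $A$-invariant, then $G$ can be taken to be an $A$-graph.
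\end{lemma}

\begin{proof}
In the invariant case work in $H/A$, and at the end lift each new edge
to an $A$-orbit of edges. Join non-adjacent nodes of degree less than
$d$ for as long as possible. If deficient nodes remain, they form a
clique. Let $u,v$ be two of them. If there is only one, its deficiency
is even, and we take $u=v$. There are at least $10d^2$ nodes, so some
node $x$ is at distance greater than $2$ from $u$ and from $v$. It has
degree $d$, so it lies on an added edge $xy$. Replace $xy$ by $ux$ and
$vy$, and continue. The total deficiency drops at every step.

The added edges form a graph of degree at most $b$, which gives the
bound for $\lambda$. For $|S|\leq D^{-23}|\Gh|$, at least
$(d-b-21D^{2/3})|S|$ arcs from $S$ in $H$ are unshared. Their heads
are distinct unique neighbors, and the added edges spoil at most
$b|S|$ of them.
\end{proof}

\subsection{Choosing an invariant subgraph}
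We now prove Theorem~\ref{sym}. We need the following result of Bilu
and Linial (\cite[Lemma~3.3]{BL}). Let $R$ be a real symmetric matrix
with zero diagonal whose rows have $\ell^1$-norm at most $\Delta$. If
$0<\alpha\leq\Delta$ and
$|\langle R\one_U,\one_{U'}\rangle|\leq\alpha\sqrt{|U||U'|}$ for all
disjoint $U,U'$, then $\|R\|$ is at most an absolute constant times
$\alpha(1+\log(\Delta/\alpha))$.

Let $d$ be large in terms of $\eps$, and put
\[ D=\lfloor(\eps d/50)^{3/2}\rfloor,\qquad
   \alpha=20\sqrt{d\log d},\qquad q=(d-2\alpha)/D. \]
Then $d\leq D\leq d^{3/2}$ and $qD^{2/3}\leq 9\sqrt{d/\eps}$. Keep
each edge of $Y=\Gh/A$ independently with probability $q$. Let $Y'$ be
the resulting graph, and $H$ its preimage in $\Gh$. Decomposing under
$A$, the matrix $\Ad(H)-q\Ad(\Gh)$ becomes a direct sum of symmetric
matrices $R_\chi$, indexed by the characters of $A$. Here
$R_1=\Ad(Y')-q\Ad(Y)$, and $R_\chi$ is obtained from $R_1$ by
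multiplying the entries by signs which do not depend on $Y'$.

To each nonempty set $W$ of nodes which is connected in $Y$ we attach
a bad event. If $W$ is a single node, the event is that its degree in
$Y'$ differs from $qD$ by more than $\alpha$. Otherwise the event is
that
\begin{equation}
\label{disc}
|\langle R_\chi\one_U,\one_{U'}\rangle|\leq\alpha\sqrt{|U||U'|}
\end{equation}
fails for some partition $W=U\sqcup U'$ with $1\leq|U|\leq|U'|$ and
$\alpha\sqrt{|U||U'|}\leq 2d|U|$, and for some $\chi$. When $|W|<r$ we
consider only $\chi=1$.

The inner product in (\ref{disc}) is a sum of independent centered
terms, bounded by $1$, of total variance at most $d|U|$. By
Bernstein's inequality (\ref{disc}) fails with probability at most
$2\exp(-\alpha^2|U'|/4d)\leq 2d^{-50|W|}$. At most $2^{|W|}$
partitions and $2^{|W|}$ characters are involved, so the bad event has
probability at most $d^{-40|W|}$. Bernstein's inequality gives the
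same bound for a single node.

The event for $W$ depends only on the edges meeting $W$. A node lies
in at most $D^{2w}\leq d^{3w}$ connected sets of size $w$. Put
$x_W=d^{-20|W|}$. The sum of $x_{W'}$ over the sets $W'$ which meet
$W$ or are adjacent to it is at most
$(D+1)|W|\sum_{w\geq1}d^{-17w}\leq|W|/2$. Hence
$x_W\prod(1-x_{W'})\geq x_We^{-|W|}\geq d^{-40|W|}$. By the Lov\'asz
local lemma some $Y'$ avoids all the bad events. Since $Y$ has $O(r)$
edges, we can find one in time $2^{O(r)}$ by trying all subgraphs and
checking all events.

For this $Y'$ the degrees lie in $[d-3\alpha,d-\alpha]$, and the rows
of $R_\chi$ have $\ell^1$-norm at most $2d$. The latter fact gives
(\ref{disc}) for the partitions which we excluded. So (\ref{disc})
holds for all disjoint $U,U'$ with connected union $W$, provided
$\chi=1$ or $|W|\geq r$. If $|W|<r$, then $D|W|\leq|Y|$. As
$\lambda(Y)\leq\lambda(\Gh)$, the number $e(U,U')$ of edges of $Y$
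between $U$ and $U'$ is then at most $14D^{2/3}\sqrt{|U||U'|}$. Hence
for every $\chi$, and $d$ large,
\[ |\langle R_\chi\one_U,\one_{U'}\rangle|
   \leq\langle R_1\one_U,\one_{U'}\rangle+2q\,e(U,U')
   \leq 2\alpha\sqrt{|U||U'|}. \]
Summing over the components of $U\cup U'$ and using the
Cauchy--Schwarz inequality extends the bound $2\alpha\sqrt{|U||U'|}$
to all disjoint $U,U'$. So every $\|R_\chi\|$ is at most an absolute
constant times $\alpha\log d$. Lemma~\ref{complete} with $b=3\alpha$
now gives Theorem~\ref{sym}, because $D^{-23}\geq d^{-35}$. \qed

\section{Two special cases}

\noindent{\bf A.}\ For a single network no symmetry is needed, and we
can choose the subgraph better. We use the constructive form, due to
Ezeunala and Jiang (\cite{EzJ}), of the solution of the
Kadison--Singer problem by Marcus, Spielman and Srivastava
(\cite{MSS}). Given rational Hermitian matrices $T_e$ of rank at most
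one, it finds in deterministic polynomial time signs $s_e=\pm1$ with
\[ \Bigl\|\sum_es_eT_e\Bigr\|\leq
   13\Bigl\|\sum_eT_e^2\Bigr\|^{1/2}. \]
We apply it by the usual method of repeated halving.

Let $\eps$ and $d$ be as in Theorem~\ref{onecolor}. Put
$d'=d-\lceil100\sqrt d\,\rceil$, and let $D=2^Jd'$ with $J$ the
largest integer for which $D\leq(\eps d/50)^{3/2}$. Then $J\geq1$ and
$d\leq D\leq d^{3/2}$. For an edge $e=uv$ of $\Gh$ let
$T_e=(\one_u+\one_v)(\one_u+\one_v)^t$, so that $T_e^2=2T_e$. For a
subgraph $H$, the matrix $T(H)=\sum_{e\in H}T_e$ is $\Ad(H)$ plus the
diagonal matrix of degrees. Put $\Delta_j=D/2^j$. We construct
$\Gh=H_0\supset\dots\supset H_J$ with
\begin{equation}
\label{halve}
\|T(H_j)-2^{-j}T(\Gh)\|\leq 90\sqrt{\Delta_j}.
\end{equation}
Suppose that $H_j$ is given. Looking at the diagonal, its degrees are
within $90\sqrt{\Delta_j}\leq\Delta_j$ of $\Delta_j$. Hence
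$\|\sum_{e\in H_j}T_e^2\|\leq 8\Delta_j$. Choose signs as above, and
let $H_{j+1}$ consist of the edges with $s_e=1$. Then
$\|T(H_{j+1})-T(H_j)/2\|\leq 26\sqrt{\Delta_{j+1}}$. As
$90/\sqrt2+26<90$, we get (\ref{halve}) for $j+1$.

The graph $H_J$ satisfies the hypotheses of Lemma~\ref{complete} with
$q=2^{-J}$, $\beta=180\sqrt d$ and $b=200\sqrt d$. By the maximality
of $J$,
\[ 13qD^{2/3}=13d'D^{-1/3}\leq 13\cdot2^{1/3}\sqrt{50d/\eps}
   \leq 116\sqrt{d/\eps}. \]
Since $116+180+200<500$, Theorem~\ref{onecolor} follows.

\medskip
\noindent{\bf B.}\ The complexes considered in \cite{CLRTT} have
bipartite, unbalanced graphs in each direction. Our construction
adapts to this case, where we make no claim about eigenvalues. Fix
positive integers $a,b$, let $m$ be large, and take $\Gh$ of degree
$D=abm$ on the set $V$. Index its matchings by triples $(i,j,l)$ with
$i\leq a$, $j\leq b$, $l\leq m$. Form a bipartite graph with sides
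$V\times\{1,\dots,b\}$ and $V\times\{1,\dots,a\}$ by joining $(x,j)$
to $(y,i)$ whenever a matching $(i,j,l)$ sends $x$ to $y$. This is an
$A$-graph of bidegree $(am,bm)$ with $O(r)$ orbits.

Let $S$ be a set of at most $D^{-23}|V|$ nodes on either side. The
arcs from $S$ inject into the arcs of $\Gh$ from the projection of $S$
to $V$. Shared arcs go to shared arcs, since $\Gh$ is simple. By
Proposition~\ref{host} at most $21(abm)^{2/3}|S|$ arcs from $S$ are
shared, a proportion which tends to $0$ as $m\to\infty$.

The quotient of the Cartesian product in Section 1 applies to these
graphs without change. In every dimension $g$ it gives a cubical
complex on $n$ nodes whose directional graphs are lossless from both
sides, for sets of up to a constant times $n/(\log n)^{g-1}$ nodes.
The rational ratio of the two degrees and the loss $\eps$ can be
prescribed separately in each direction.

\begin{thebibliography}{ABNNR}

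\bibitem[ACKM]{ACKM} N. Agarwal, K. Chandrasekaran, A. Kolla, V. Madan,
{\em On the expansion of group-based lifts}, SIAM J. Discrete Math. 33
(2019).

\bibitem[ABNNR]{ABNNR} N. Alon, J. Bruck, J. Naor, M. Naor, R. Roth,
{\em Construction of asymptotically good low-rate error-correcting
codes through pseudo-random graphs}, IEEE Trans. Inform. Theory 38
(1992).

\bibitem[ALW]{ALW} N. Alon, A. Lubotzky, A. Wigderson, {\em Semi-direct
product in groups and zig-zag product in graphs: connections and
applications}, FOCS 2001.

\bibitem[BL]{BL} Y. Bilu, N. Linial, {\em Lifts, discrepancy and nearly
optimal spectral gap}, Combinatorica 26 (2006).

\bibitem[CRVW]{CRVW} M. Capalbo, O. Reingold, S. Vadhan, A. Wigderson,
{\em Randomness conductors and constant-degree lossless expanders},
STOC 2002.

\bibitem[CLRTT]{CLRTT} I. Cohen, I. Leigh, A. Reiner, A. Ta-Shma,
E. Tzalik, {\em Good quantum locally testable codes from lossless
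cubical complexes}, arXiv:2610.00525.

\bibitem[DLV]{DLV} I. Dinur, T.-C. Lin, T. Vidick, {\em Expansion of
higher-dimensional cubical complexes with application to quantum
locally testable codes}, arXiv:2402.07476.

\bibitem[ErJ]{ErJ} M. Ershov, A. Jaikin-Zapirain, {\em Property (T) for
noncommutative universal lattices}, Invent. Math. 179 (2010).

\bibitem[EzJ]{EzJ} E. Ezeunala, H. Jiang, {\em Kadison--Singer in
deterministic polynomial time}, arXiv:2609.17266.

\bibitem[Fri]{Fri} J. Friedman, {\em A proof of Alon's second
eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. 195
(2008).

\bibitem[HLMOZ]{HLMOZ} J.-T. Hsieh, T.-C. Lin, S. Mohanty,
R. O'Donnell, R. Y. Zhang, {\em Explicit two-sided vertex expanders
beyond the spectral barrier}, arXiv:2411.11627.

\bibitem[HLMRZ]{HLMRZ} J.-T. Hsieh, A. Lubotzky, S. Mohanty, A. Reiner,
R. Y. Zhang, {\em Explicit lossless vertex expanders},
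arXiv:2504.15087.

\bibitem[JMOPT]{JMOPT} F. G. Jeronimo, T. Mittal, R. O'Donnell,
P. Paredes, M. Tulsiani, {\em Explicit abelian lifts and quantum LDPC
codes}, ITCS 2022.

\bibitem[JL]{JL} B. Jordan, R. Livn\'e, {\em The Ramanujan property for
regular cubical complexes}, Duke Math. J. 105 (2000).

\bibitem[Kah]{Kah} N. Kahale, {\em Eigenvalues and expansion of regular
graphs}, J. ACM 42 (1995).

\bibitem[KK]{KK} A. Kamber, T. Kaufman, {\em Combinatorics via closed
orbits: number theoretic Ramanujan graphs are not unique neighbor
expanders}, STOC 2022.

\bibitem[KO]{KO} T. Kaufman, I. Oppenheim, {\em Construction of new
local spectral high dimensional expanders}, STOC 2018.

\bibitem[LH]{LH} T.-C. Lin, M.-H. Hsieh, {\em Good quantum LDPC codes
with linear time decoder from lossless expanders}, preprint, 2022.

\bibitem[Liv]{Liv} R. Livn\'e, {\em Designing communication networks
via Hilbert modular forms}, arXiv preprint, June 2001.

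\bibitem[LPS]{LPS} A. Lubotzky, R. Phillips, P. Sarnak, {\em Ramanujan
graphs}, Combinatorica 8 (1988).

\bibitem[MSS]{MSS} A. Marcus, D. Spielman, N. Srivastava,
{\em Interlacing families II: mixed characteristic polynomials and the
Kadison--Singer problem}, Ann. of Math. 182 (2015).

\end{thebibliography}

\end{document}
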